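# Weighted pull-backs in quasiregular dynamics: the Bergweiler–Nicks conjecture, repelling periodic points and maximal entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Bergweiler and of Bergweiler and Nicks on Julia sets of non-uniformly quasiregular maps. For every uniformly quasiregular map of degree $d\ge2$ of a closed manifold, we prove that repelling periodic points are dense in the Julia set, that the topological entropy is $\log d$, and that the measure of maximal entropy is unique. The main tool is a regularity estimate for measures obtained by weighted equidistribution of preimages.

## 1. Results

Throughout, $n\ge2$, and $M$ is either $\mathbb R^n$ or a closed, connected, oriented Riemannian $n$-manifold, with distance $|x-y|$. The map $f\colon M\to M$ is non-constant and quasiregular. It has inner and outer dilatations $K_I(f),K_O(f)$, local index $i_f(x)$, and branch set $B_f=\{i_f>1\}$. Put
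$$K_\infty(f)=\inf_{k\ge1}K_I(f^k)^{1/k}.$$
The map is *uniformly quasiregular* (uqr) if the dilatations of its iterates are bounded. In that case $K_\infty(f)=1$.

Write $O^+(U)=\bigcup_{k\ge1}f^k(U)$ and $O^-(x)=\bigcup_{k\ge0}f^{-k}(x)$. The exceptional set $E(f)$ consists of the points with finite $O^-(x)$. As in [B1, BN], the *Julia set* $J(f)$ is the set of $x$ such that $M\setminus O^+(U)$ has conformal capacity zero for every neighbourhood $U$ of $x$. For uqr maps of closed manifolds of degree at least two, this is the usual Julia set (see §6). We write $H_p$ for the Hausdorff measure with gauge $(\log 1/t)^{-p}$.

The basic properties expected of a Julia set are:

1. $J(f)\subset\overline{O^-(x)}$ for all $x\notin E(f)$;
2. $J(f)=\overline{O^-(x)}$ for all $x\in J(f)\setminus E(f)$;
3. $M\setminus O^+(U)\subset E(f)$ for every open $U$ meeting $J(f)$;
4. $J(f)$ is perfect;
5. $J(f^l)=J(f)$ for all $l\ge1$.

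### Maps of transcendental type

A quasiregular map of $\mathbb R^n$ is of transcendental type if it has an essential singularity at $\infty$. Bergweiler and Nicks [BN] proved properties 1–5 and $\operatorname{cap}J(f)>0$ under any one of four extra hypotheses: $n=2$, local Lipschitz continuity, bounded local index, or absence of the "pits effect". They conjectured that properties 1–5 always hold.

**Theorem A.** *Let $f\colon\mathbb R^n\to\mathbb R^n$ be quasiregular of transcendental type. Then properties 1–5 hold. Moreover, let $X$ be any infinite closed set with $f^{-1}(X)\subset X$, for example $J(f)$. Then $X$ has positive capacity, $H_p(X)=\infty$ for all $p>0$, and $X$ contains compact invariant sets of arbitrarily large topological entropy.*

The last assertion extends the infinite entropy theorem for entire functions [We, BFP].

### Maps of closed manifolds

For $f\colon S^n\to S^n$ with $\deg f>K_I(f)$, Bergweiler [B1] proved properties 1–3 when $f$ is Lipschitz. He proved $\operatorname{cap}J(f)>0$ when $f$ is Lipschitz or $J(f)\cap B_f=\emptyset$. He conjectured that these extra hypotheses are unnecessary. This was known for $n=2$, by work of Sun and Yang and of Bergweiler; see [B2].

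For uqr maps, Okuyama and Pankka [OP1] constructed an equilibrium measure. They proved equidistribution of preimages for starting points outside a set of Hausdorff dimension at most $n-1$.

**Theorem B.** *Let $M$ be closed and $d=\deg f>K_\infty(f)$. Then $E(f)$ is finite and disjoint from $J(f)$. There is a non-atomic, invariant, mixing probability measure $\mu$ with support $J(f)$ such that*
$$d^{-k}\sum_{x\in f^{-k}(y)}i_{f^k}(x)\,\delta_x\longrightarrow\mu$$
*weakly, locally uniformly in $y\in M\setminus E(f)$. Properties 1–5 hold, $\operatorname{cap}J(f)>0$, and $h_\mu(f)\ge\log(d/K_\infty(f))$.*

*If $M=S^n$ and $1<K_I(f)<d$, then $H_p(J(f))>0$ for $p=(n-1)\log d/\log K_I(f)$.*

The planar examples in [B2] show that this exponent cannot be increased in general.

### Uniformly quasiregular maps

A fixed point $z$ of $f^k$ is *repelling* if $f^k$ is injective near $z$ and the iterates of the local inverse converge to $z$ uniformly near $z$.

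Density of repelling periodic points in the Julia set of a uqr map was known under extra hypotheses. These include:

- an empty or disconnected Fatou set [HMM];
- a Julia set not contained in the closure of the post-branch set [S];
- a Cantor Julia set, for maps of polynomial type [FS];
- a Julia set that is a topological circle [FM].

Further sufficient conditions are in [OP2].

Kangasniemi, Okuyama, Pankka and Sahlsten [KOPS], following Gromov, proved $h_{\rm top}(f)\le\log\deg f$ for all uqr maps. They proved equality when $M$ is not a rational cohomology sphere. They left the remaining case, which includes $S^n$, as an open question.

**Theorem C.** *Let $M$ be closed, let $f$ be uqr of degree $d\ge2$, and let $\mu$ be as in Theorem B.*

*(a) Repelling periodic points are dense in $J(f)$. In fact, for every open $W\subset M$,*
$$\liminf_{k\to\infty}d^{-k}\,\#\{\text{repelling fixed points of }f^k\text{ in }W\cap J(f)\}\ \ge\ \mu(W).$$

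*(b) We have $\mu(B_f)=0$ and $h_{\rm top}(f)=\log d$, and $\mu$ is the unique measure of maximal entropy.*

As explained in [KOPS], the equality in (b) is Shub's entropy conjecture for these maps. We do not prove a matching upper bound in (a).

### Method

Arosio, Benini, Fornæss and Peters [ABFP] construct invariant measures for certain entire functions by placing freely chosen probability weights $Q(w,z)$ on the preimages $z$ of $w$. Their measure is stationary for the resulting backward Markov chain, and its entropy is computed from the weights.

We apply this idea to quasiregular maps, requiring $Q(w,z)\le i_f(z)/D$ with $D>K_I(f)$. Branching allows such a measure to concentrate: a ball on which $f$ has multiplicity $m$ may carry $m$ times more mass. But the same multiplicity gains a factor $m$ in the capacity inequality. The two factors cancel, so no information about the branch set is needed.

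## 2. Standard facts

We refer to [R]. Put $N(A,y)=\sum_{x\in A\cap f^{-1}(y)}i_f(x)$.

**(F1)** The map $f$ is open and discrete. The local index is upper semicontinuous, and multiplicative under composition. The set $f(B_f)$ has volume zero.

If $U$ is open and relatively compact, then $N(U,\cdot)$ is bounded, and it equals the Brouwer degree off $f(\partial U)$. There it is locally constant and stable under uniform perturbation of $f$. A relatively compact component of the preimage of a domain is mapped properly onto that domain, with constant multiplicity, called its degree.

**(F2)** For $\varphi\in C_c(M)$, the function $T\varphi(y)=\sum_{x\in f^{-1}(y)}i_f(x)\varphi(x)$ is continuous. It lies in $W^{1,n}$ if $\varphi$ is smooth [HKM, Lemmas 14.30, 14.31]. The pull-back of a measure is defined by $\int\varphi\,df^*\nu=\int T\varphi\,d\nu$. Thus $f^*\nu(A)=\int N(A,y)\,d\nu(y)$.

**(F3)** Let $(G,F)$ be a condenser in $\mathbb R^n$ with $N(F,y)\ge m$ for all $y\in f(F)$. Then [R, Theorem II.10.11]
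$$\operatorname{cap}(f(G),f(F))\le\frac{K_I(f)}m\operatorname{cap}(G,F).$$
Also $\operatorname{cap}(B(0,b),\bar B(0,a))=\omega_{n-1}(\log(b/a))^{1-n}$.

**(F4)** A uniformly bounded family of $K$-quasiregular maps from a domain to $\mathbb R^n$ is locally equicontinuous. Its limits are $K$-quasiregular or constant.

**(F5)** Suppose a probability measure on a compact set $X$ satisfies $\nu(\bar B(x,r))\le C(\log1/r)^{-p}$ for all $x$ and all small $r$. Then $H_p(X)>0$, by the mass distribution principle. If $p>n-1$, it follows that $\operatorname{cap}X>0$ [Wa].

## 3. Multiplicity against capacity

Call $K>1$ *admissible* if $K>K_I(f)$, or if $K=K_I(f)$ and $M$ is $\mathbb R^n$ or the round sphere. Define
$$s(x,r)=\max_{z\in\bar B(x,r)}|f(z)-f(x)|,\qquad m(x,r)=\max_yN(\bar B(x,r),y)\ \ge\ i_f(x).$$
The following is a uniform version of Martio's estimate [R, Theorem III.4.7]. It uses the multiplicity at scale $r$ in place of the local index.

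**Lemma 1.** *Let $K$ be admissible and $Y\subset M$ compact. There is $C_0>0$ such that, for all sufficiently small $r$ and all $x\in Y$,*
$$\log\frac1{s(x,r)}\ \ge\ \Big(\frac{m(x,r)}K\Big)^{1/(n-1)}\Big(\log\frac1r-C_0\Big).$$

*Proof.* First let $M=\mathbb R^n$. Choose $\rho>0$ and $N_0$ such that $f(B(x,2\rho))\subset B(f(x),1)$ and $N(B(x,2\rho),\cdot)\le N_0$ for all $x\in Y$. Translate so that $x=f(x)=0$. Let $r<\rho$, and write $s=s(x,r)$ and $m=m(x,r)$. Let $U$ be the component of $B(0,2\rho)\cap f^{-1}(B(0,2s))$ containing $\bar B(0,r)$.

We first bound the size of $U$. Let $S_t=\partial B(0,t)$, and suppose $U$ meets $S_R$, where $r<R\le\rho$. For $r<t<R$ choose $a\in S_t\cap U$. Since $f$ is open, $\partial f(B(0,t))\subset f(S_t)$, so $\operatorname{diam}f(S_t)\ge s$. By connectedness there is $b\in S_t$ with $|f(a)-f(b)|=s/2$.

Put $v=\chi(|f|/s)f$, where $\chi$ is a fixed smooth function equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Then $|v(a)-v(b)|=s/2$. The Sobolev embedding on spheres gives $s^n\le Ct\int_{S_t}|Dv|^n$ for almost every $t\in(r,R)$. Hence
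$$s^n\log\frac Rr\le C\int_{B(0,\rho)\cap\{|f|\le4s\}}|Df|^n\le C'K_O(f)N_0\,s^n.$$
So there is $A>1$, independent of $x$ and $r$, such that $U\subset B(0,Ar)$ whenever $Ar<\rho$.

For such $r$, the map $f\colon U\to B(0,2s)$ is proper, of degree at least $m$. Apply (F3) with $G=B(0,\rho)$ and $F=U\cap f^{-1}(\bar B(0,s))$. Since $f(G)\subset B(0,1)$ and $f(F)=\bar B(0,s)$, monotonicity of capacity gives
$$\Big(\log\frac1s\Big)^{1-n}\le\frac{K_I(f)}m\Big(\log\frac\rho{Ar}\Big)^{1-n}.$$
This is the assertion.

On a closed manifold, use normal coordinates at $x$ and $f(x)$. They preserve distances to the centres. If $K>K_I(f)$ and $\rho$ is small, the inner dilatation in these coordinates is at most $K$, uniformly in $x$. On the round sphere use stereographic coordinates centred at $x$ and $f(x)$. These are conformal, and change $r$ and $s$ only by bounded factors. ∎

Given $x$ and $r$, we will follow the balls
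$$B_j=\bar B(x_j,r_j),\qquad x_j=f^j(x),\quad r_0=r,\quad r_{j+1}=s(x_j,r_j).\tag{1}$$
They satisfy $f(B_j)\subset B_{j+1}$.

**Proposition 2.** *Let $K$ be admissible, let $D>K$, and put $p=(n-1)\log D/\log K$. Let $\nu_0,\nu_1,\dots$ be probability measures on a compact set $Y$ such that*
$$f_*\nu_j=\nu_{j+1},\qquad D\nu_j\le f^*\nu_{j+1},\qquad\lim_{r\to0}\sup_{j,x}\nu_j(\bar B(x,r))=0.$$
*Then $\nu_0(\bar B(x,r))\le C(\log1/r)^{-p}$ for all $x$ and all $r<1/2$. The constant $C$ depends only on $f,Y,K,D$.*

*Proof.* Let $\alpha=K^{-1/(n-1)}$, so that $\alpha^p=1/D$. Put
$$\ell(r)=\log\frac1r+\frac{\alpha C_0}{1-\alpha}.$$
Let $x\in Y$, $m=m(x,r)$ and $s=s(x,r)$. If $m=1$, Lemma 1 gives $\ell(s)\ge\alpha\ell(r)$. If $m\ge2$, it gives
$$\ell(s)^p\ge D^{-1}m^{p/(n-1)}(\log(1/r)-C_0)^p.$$
Since $p>n-1$, there are $r_*\in(0,1/2)$ and $\lambda>1$ such that, for $r\le r_*$, we have $\ell(s)>0$ and
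$$\ell(s)^p\ge\frac mD\,\ell(r)^p,\qquad\text{and}\qquad\ell(s)^p\ge\lambda\frac mD\,\ell(r)^p\quad\text{if }m\ge2.\tag{2}$$

It suffices to treat $x\in\operatorname{supp}\nu_0$ and $r\le r_*$. In (1) we then have $x_j\in\operatorname{supp}\nu_j\subset Y$. Put $a_j=\nu_j(B_j)$ and $m_j=m(x_j,r_j)$. The first two hypotheses give
$$0<a_j\le a_{j+1}\le1,\qquad a_j\le\frac{m_j}D\,a_{j+1}.\tag{3}$$
By (2) and (3), $a_j\ell(r_j)^p\le a_{j+1}\ell(r_{j+1})^p$ whenever $r_j\le r_*$. If there is a first $j$ with $r_j>r_*$, we obtain $a_0\ell(r)^p\le\ell(r_*)^p$, as required.

Suppose instead that $r_j\le r_*$ for all $j$. By (3), $a_j/a_{j+1}\to1$, so $m_j\ge2$ for all large $j$. By (2), $a_j\ell(r_j)^p\to\infty$. Thus $r_j\to0$ while $a_j\ge a_0>0$. This contradicts the third hypothesis. ∎

**Proposition 3.** *Let $\nu$ be a non-atomic invariant probability measure with compact support.*

*(a) We have $\int\log i_f\,d\nu\le\log K_\infty(f)$.*

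*(b) If $D\nu\le f^*\nu$, then $h_\nu(f)\ge\log(D/K_\infty(f))$.*

*Proof.* (a) Since $\int\log i_{f^k}\,d\nu=k\int\log i_f\,d\nu$, it suffices to prove the bound $\log K_I(f)$ and apply it to the iterates.

Suppose $\int\log i_f\,d\nu>\log K'$ for some $K'>K_I(f)$. Put $L(r)=(\log1/r)^{n-1}$. Lemma 1, with $K_I(f)<K<K'$, gives $r_*\in(0,1)$ such that $s(x,r)<1$ and
$$L(s(x,r))\ge\frac{i_f(x)}{K'}L(r)\qquad(x\in\operatorname{supp}\nu,\ r\le r_*).$$
By Birkhoff's theorem there is $x\in\operatorname{supp}\nu$ for which $\pi_k=\prod_{j<k}(i_f(x_j)/K')$ tends to infinity. Choose $r$ so small that $L(r)\inf_{k\ge0}\pi_k\ge L(r_*)$.

By induction, the radii in (1) satisfy $r_k\le r_*$ and $L(r_k)\ge\pi_kL(r)$. So $r_k\to0$, while $\nu(B_k)\ge\nu(B_0)>0$. By compactness $\nu$ has an atom, a contradiction.

(b) Write $\nu=w\,f^*\nu$ with $0\le w\le1/D$, and put
$$\nu_y=\sum_{x\in f^{-1}(y)}w(x)i_f(x)\delta_x.$$
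Then $\nu=\int\nu_y\,d\nu(y)$. Since $f_*\nu=\nu$, the $\nu_y$ are almost surely probability measures, and they are the conditional measures of $\nu$ on the fibres of $f$. They are almost surely finitely supported.

Let $\mathcal B$ be the Borel $\sigma$-algebra. For a finite partition $\xi$ of $\operatorname{supp}\nu$,
$$h_\nu(f)\ge H_\nu\Big(\xi\,\Big|\bigvee_{j\ge1}f^{-j}\xi\Big)\ge H_\nu(\xi\mid f^{-1}\mathcal B)=\int H_{\nu_y}(\xi)\,d\nu(y).$$
Let the mesh of $\xi$ tend to zero. Fatou's lemma gives
$$h_\nu(f)\ge-\int\log(w\,i_f)\,d\nu\ge\log D-\int\log i_f\,d\nu.$$
Now apply (a). ∎

## 4. Proof of Theorem A

Let $f$ and $X$ be as in Theorem A. We use four known facts. The first three are collected in [BN, §2].

- **Rickman's theorem.** All but finitely many points have infinitely many preimages. Hence $E(f)$ is finite and all iterates of $f$ are of transcendental type.
- **Miniowitz's theorem.** There is $q=q(n,K)$ such that a family of $K$-quasiregular maps is normal if each member omits $q$ points whose mutual chordal distances are bounded below uniformly. A limit of maps into $\mathbb R^n$ is either finite everywhere or identically $\infty$.
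- **Growth.** $\log\max_{|x|=r}|f(x)|/\log r\to\infty$ as $r\to\infty$.
- **Harnack's inequality** [HKM, Chapters 6 and 14]. If $h$ is $K$-quasiregular with $|h|>1$ on a domain $G$, and $L\subset G$ is compact, then $\max_L\log|h|\le C(n,K,G,L)\min_L\log|h|$.

We first construct the weights. The rescaling dichotomy below, and the covering argument in its second case, follow [BN].

**Lemma 4.** *For every integer $D\ge2$ there are a non-empty compact set $Y\subset X$, constants $\delta>0$ and $\theta<1$, and weights $Q(w,z)\ge0$, defined for $w\in Y$ and $z\in Y\cap f^{-1}(w)$, such that*
$$\sum_zQ(w,z)=1,\qquad Q(w,z)\le\frac{i_f(z)}D,\qquad\sum_{z\in A}Q(w,z)\le\theta\quad\text{if }\operatorname{diam}A<\delta.$$

*Proof.* Choose distinct $a_1,\dots,a_q\in X$ with $f^{-1}(a_1)$ infinite, and let $Z=f^{-1}(\{a_1,\dots,a_q\})\subset X$. Take $z_k\in f^{-1}(a_1)$ with $R_k=|z_k|\to\infty$. Passing to a subsequence, we may assume that $z_k/R_k\to e$, and that $(Z/R_k)\cup\{\infty\}$ converges in the chordal Hausdorff metric to $F\cup\{\infty\}$, where $F\subset\mathbb R^n$. Then $0,e\in F$ and $|e|=1$.

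Put $h_k(x)=f(R_kx)$ and $g_k=h_k/R_k$. For every $t>0$,
$$\frac{\max_{|x|=t}\log|h_k(x)|}{\log R_k}\to\infty.\tag{4}$$

*Case 1: $F$ is finite.* On each compact subset of the domain $G=\mathbb R^n\setminus F$, the maps $h_k$ eventually omit $a_1,\dots,a_q$. So they form a normal family in $G$. Applying (4) to a sphere in $G$ shows that $h_k\to\infty$ locally uniformly in $G$. Harnack's inequality and (4) then give $g_k\to\infty$ locally uniformly in $G$.

Choose $\varepsilon<1/4$ such that the spheres of radius $\varepsilon$ about $0$ and $e$ avoid $F$. Put
$$V_0=B(0,\varepsilon R_k),\qquad V_1=B(R_ke,\varepsilon R_k),\qquad V=\bar B(0,2R_k).$$
For large $k$, the sets $f(\partial V_0)$ and $f(\partial V_1)$ avoid $V$. Hence $N(V_j,w)$ equals a constant $d_j$ for $w\in V$. Taking $w=a_1$ shows that $d_0\ge D$ and $d_1\ge1$ for large $k$.

Fix such a $k$ and let $Y=X\cap V$. Put $Q(w,z)=i_f(z)/(d_0+d_1)$ for $z\in V_0\cup V_1$, and $Q(w,z)=0$ otherwise. The conclusion holds with $\delta=\operatorname{dist}(V_0,V_1)$ and $\theta=\max(d_0,d_1)/(d_0+d_1)$.

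*Case 2: $F$ is infinite.* Let $b=2D+4q$. Choose distinct $u_1,\dots,u_b\in F$, and distinct positive radii $t_1,\dots,t_b$ different from all the $|u_j|$. After passing to a subsequence, points where $|g_k|$ is maximal on $\{|x|=t_j\}$ converge to a point $v_j$.

Join $u_j$ to $v_j$ by pairwise disjoint arcs. Thicken these to bounded domains $U_j$ with disjoint closures. No subsequence of $(g_k)$ converges locally uniformly in $U_j$, because its limit would be $0$ at $u_j$ and $\infty$ at $v_j$. By Miniowitz's theorem, for large $k$ each $g_k(U_j)$ contains all but at most $q$ of the sets $\overline{U_l}$. Fix such a $k$, large enough that every $R_kU_j$ meets $Z$.

Let $I$ be the set of $l$ such that $\overline{U_l}\subset g_k(U_j)$ for at least $b/2$ indices $j$. This inclusion fails for at most $qb$ pairs, so $I$ omits at most $2q$ indices. For each $l\in I$, the inclusion therefore holds for at least $b/2-2q=D$ indices $j\in I$.

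Put $Y=X\cap\bigcup_{l\in I}R_k\overline{U_l}$. Every $w\in Y$ has $D$ preimages in $Y$ lying in different sets $R_kU_j$. Give each of them weight $1/D$. Take $\theta=1/D$, and let $\delta$ be the least distance between the sets $R_kU_j$. ∎

**The measure.** Let $\sigma_0$ be a Dirac mass in $Y$, and define
$$\sigma_{k+1}=\sum_w\sigma_k(\{w\})\sum_zQ(w,z)\delta_z.$$
These probability measures on $Y$ satisfy
$$f_*\sigma_{k+1}=\sigma_k,\qquad D\sigma_{k+1}\le f^*\sigma_k,\qquad\sigma_{k+1}(A)\le\theta\sigma_k(f(A))\quad\text{if }\operatorname{diam}A<\delta.$$
Let $\nu$ be a weak limit point of their Cesàro averages. Then $\nu$ is invariant, and $D\nu\le f^*\nu$ by (F2).

The third relation gives $\nu(B(x,r))\le\theta\nu(f(\bar B(x,r)))$ for small $r$. Hence $\nu(\{x\})\le\theta\nu(\{f(x)\})$ for every $x$. Iterating shows that $\nu$ has no atoms.

Fix an admissible $K$ and take $D>K$. Proposition 2, with all $\nu_j=\nu$, and (F5) give $\operatorname{cap}X>0$ and $H_p(X)>0$ for $p=(n-1)\log D/\log K$. Proposition 3 and the variational principle give
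$$h_{\rm top}(f|_{\operatorname{supp}\nu})\ge\log(D/K).$$
Letting $D\to\infty$ proves the assertions about $X$.

**Properties 1–5.** By [BN], $J(f)$ is closed, infinite and completely invariant. If an open set $U$ meets $J(f)$, then $\mathbb R^n\setminus O^+(U)$ is closed, backward invariant and of capacity zero. By what we have just proved it is finite, so it lies in $E(f)$. This is property 3, and properties 1 and 2 follow.

The set $J(f)$ is uncountable, and $J(f)\setminus E(f)\subset O^+(U\cap J(f))$. So $U\cap J(f)$ is uncountable, which gives property 4.

Clearly $J(f^l)\subset J(f)$. Suppose $f(x)\in J(f^l)$, and let $U$ be an open neighbourhood of $x$. By property 3 for $f^l$, the set $\bigcup_{k\ge1}f^{lk+1}(U)$ has finite complement. By Rickman's theorem, so does its image under $f^{l-1}$. Hence $x\in J(f^l)$. Thus $J(f^l)$ is closed, infinite and backward invariant under $f$. By property 1 it contains $J(f)$. ∎

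## 5. Proof of Theorem B

Put $\Lambda=T/d$ and $P\nu=f^*\nu/d$. Then $P$ is weakly continuous and $f_*P\nu=\nu$. In Steps 1–3 we assume $d>K_I(f)$ and fix an admissible $K<d$.

**Step 1: the exceptional set.** Let
$$Z=\{z:i_f(f^j(z))=d\text{ for all }j\ge0\},\qquad E=\bigcap_{k\ge0}f^k(Z).$$
The set $Z$ is compact and forward invariant, and $f^{-1}(f(z))=\{z\}$ for $z\in Z$. Hence $f(E)=E=f^{-1}(E)$.

By Lemma 1, $s(z,r)\le r/2$ for all $z\in Z$ and all small $r$. Cover $E$ by finitely many, say $b$, balls of small radius $r$ centred in $E$. Applying $f^k$ shows that $E$ is covered by $b$ closed balls of radius $2^{-k}r$ for every $k$. So $E$ is finite, and $E\subset E(f)$.

Conversely, suppose $A=O^-(x)$ is finite. Since $f^{-1}(A)\subset A$ and $f$ is onto, $f$ permutes $A$ and each point of $A$ has exactly one preimage. So $A\subset E$. Thus $E=E(f)$.

For small $r$, let $Y$ be the complement of the open $r$-neighbourhood of $E$. Then $f^{-1}(Y)\subset Y$, and orbits starting outside $Y$ converge to $E$. No orbit starting in $Z$ stays in $Y$. (If $E$ is empty, then so is $Z$, and $Y=M$.)

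**Step 2: regularity of limit measures.** Let $\mathcal P$ be the set of probability measures on $Y$, and let $\mathcal L=\bigcap_kP^k(\mathcal P)$. This is a decreasing intersection of non-empty compact sets, and $P\mathcal L=\mathcal L$. So each $\nu_0\in\mathcal L$ begins a sequence in $\mathcal L$ with $\nu_j=P\nu_{j+1}$. We have
$$\nu_0(\{x\})=\nu_k(\{f^k(x)\})\prod_{j<k}\frac{i_f(f^j(x))}d.$$
If this were positive, the orbit of $x$ would stay in $Y$ and enter $Z$, which is impossible. So no measure in $\mathcal L$ has an atom.

By compactness, $\sup_{\nu\in\mathcal L,\,x\in M}\nu(\bar B(x,t))\to0$ as $t\to0$. Proposition 2 now gives
$$\nu(\bar B(x,t))\le C(\log1/t)^{-p}\qquad(\nu\in\mathcal L,\ t<1/2),\tag{5}$$
where $p=(n-1)\log d/\log K>n-1$.

**Step 3: $\mathcal L$ is a single measure.** Let $u\in W^{1,n}(M)$ be continuous, with mean $\bar u$. We claim that
$$\Big|\int u\,d\nu-\bar u\Big|\le C\|\nabla u\|_n\qquad(\nu\in\mathcal L).\tag{6}$$
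The standard potential estimate (see [OP1, Lemma 7.3]) is
$$|u(x)-\bar u|\le C\int|\nabla u(y)|\,|x-y|^{1-n}\,dy.$$
It therefore suffices to bound $I(y)=\int|x-y|^{1-n}d\nu(x)$ in $L^{n/(n-1)}$. This is a case of Wolff's inequality, which we prove directly.

For $j\ge2$ let $a_j(y)=2^{j(n-1)}\nu(\bar B(y,2^{-j}))$. Then $I\le C+C\sum_ja_j$ and $\int a_j\,dy\le C2^{-j}$. By (5), the partial sums $A_j=a_2+\dots+a_j$ satisfy $A_j\le C2^{j(n-1)}j^{-p}$. The mean value theorem gives
$$\int\Big(\sum_ja_j\Big)^{n/(n-1)}dy\le2\sum_j\int a_jA_j^{1/(n-1)}\,dy\le C\sum_jj^{-p/(n-1)}<\infty.$$
This proves (6).

Now let $\varphi$ be smooth. Off the closed null set $f^k(B_{f^k})$, the function $\Lambda^k\varphi\in W^{1,n}$ is locally the average of $\varphi\circ g$ over the $d^k$ inverse branches $g$ of $f^k$. These satisfy $|Dg|^n\le K^k\det Dg$ almost everywhere. Jensen's inequality and a change of variables give (compare [OP1, §7])
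$$\|\nabla\Lambda^k\varphi\|_n^n\le(K/d)^k\|\nabla\varphi\|_n^n.$$
For $\nu_0,\nu_0'\in\mathcal L$, with sequences as in Step 2, it follows from (6) that
$$\Big|\int\varphi\,d(\nu_0-\nu_0')\Big|=\Big|\int\Lambda^k\varphi\,d(\nu_k-\nu_k')\Big|\le C(K/d)^{k/n}\|\nabla\varphi\|_n\to0.$$
So $\mathcal L=\{\mu\}$, and $P^k\nu\to\mu$ uniformly in $\nu\in\mathcal P$. Shrinking $r$ enlarges $\mathcal L$, so $\mu$ does not depend on $r$. This proves equidistribution.

**Step 4: the case $d>K_\infty(f)$.** Apply Steps 1–3 to an iterate $f^l$ with $d^l>K_I(f^l)$. We have $E(f^l)=E(f)$, and this set is forward invariant under $f$ by the permutation argument in Step 1.

If $L$ is compact and disjoint from $E(f)$, then so is $\bigcup_{j<l}f^{-j}(L)$. Hence $P^{kl}(P^j\delta_y)\to\mu$ uniformly for $y\in L$ and $0\le j<l$. So equidistribution holds for $f$. It follows that $P\mu=\mu$, and hence $f_*\mu=\mu$.

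**Step 5: consequences.** For continuous $\varphi,\psi$,
$$\int(\varphi\circ f^k)\psi\,d\mu=\int\varphi\,\Lambda^k\psi\,d\mu\to\int\varphi\,d\mu\int\psi\,d\mu,$$
so $\mu$ is mixing. Since $P\mu=\mu$ and $f$ is open, $\operatorname{supp}\mu$ is completely invariant. It is disjoint from $E(f)$, and it has positive capacity by (5) and (F5). The forward orbit of its complement omits it, so $J(f)\subset\operatorname{supp}\mu$.

If an open set $U$ meets $\operatorname{supp}\mu$, equidistribution gives $O^+(U)\supset M\setminus E(f)$. Thus $J(f)=\operatorname{supp}\mu$, and properties 1–3 hold. Property 4 holds because $\mu$ has no atoms. Property 5 holds because all iterates have the same measure $\mu$.

Proposition 3 gives the entropy bound. The last assertion of the theorem follows from (5) with $K=K_I(f)$. ∎

## 6. Proof of Theorem C

Let $f$ be uqr of degree $d\ge2$. By Theorem B and [OP1, Theorems 1 and 2], $\mu$ is the Okuyama–Pankka measure, and its support $J=J(f)$ is the set of non-normality of the iterates.

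Since $K_\infty(f)=1$, Proposition 3 gives $\mu(B_f)=0$ and $h_\mu(f)\ge\log d$. With the upper bound of [KOPS], we obtain
$$h_\mu(f)=h_{\rm top}(f)=\log d.$$
It remains to prove (a) and uniqueness.

Below, $\varepsilon$ is always so small that normal coordinates are $2$-bi-Lipschitz on balls of radius $4\varepsilon$. In such coordinates all iterates of $f$, and their inverse branches, are $K'$-quasiregular for one constant $K'$.

### 6.1 Pull-backs of bounded degree

Let
$$B_k(x,\varepsilon)=\{z:|f^j(z)-f^j(x)|\le\varepsilon\text{ for }0\le j\le k\}.$$
Let $\nu$ be ergodic with entropy $h>0$. We use the Brin–Katok theorem [BK] in the following form. For each $\eta>0$ and all sufficiently small $\varepsilon$, almost every $x$ satisfies
$$\nu(B_k(x,\varepsilon))\le e^{-k(h-\eta)}\quad\text{for all large }k.\tag{7}$$
The bound on $\varepsilon$ does not depend on $x$. Indeed, $\liminf_k-\frac1k\log\nu(B_k(x,\varepsilon))$ does not increase along orbits, so it is almost everywhere constant.

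Let $U_k(x,\delta)$ be the component of $f^{-k}(B(f^k(x),\delta))$ containing $x$. Define
$$A_k(\varepsilon,\delta,m)=\{x:\ U_k(x,\delta)\subset B_k(x,\varepsilon),\ \ \deg(f^k|_{U_k(x,\delta)})\le m\}.$$
This set is closed, because a compact subset of $U_k(x,\delta)$ lies in $U_k(x',\delta)$ for all $x'$ near $x$. Also $f$ maps $U_{k+1}(x,\delta)$ properly onto $U_k(f(x),\delta)$. Hence $f(A_{k+1})\subset A_k$, and $\nu(A_k)$ is non-increasing in $k$.

The next lemma combines the idea of Ruelle's inequality with a rescaling argument of the kind used for conical points.

**Lemma 5.** *Let $\nu$ be ergodic with entropy $h>0$. For every sufficiently small $\varepsilon$ there are $\delta\in(0,\varepsilon)$, $m\in\mathbb N$ and $c>0$ such that $\nu(A_k(\varepsilon,\delta,m))\ge c$ for all $k$.*

*Proof.* Let $\varepsilon$ satisfy (7) with $\eta=h/2$. By (F4) and the uniform continuity of $f$, there is $\lambda\in(0,1/2)$ such that, for all $x$, all $k$ and all $r\le\varepsilon$,
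$$\bar B(x,r)\subset B_k(x,\varepsilon)\quad\Longrightarrow\quad\bar B(x,\lambda r)\subset B_{k+1}(x,\varepsilon).\tag{8}$$
Put $\rho_j=\lambda^j\varepsilon$. The set of $x$ with $\nu(\bar B(x,\rho_j))<\rho_j^{n+1}$ has measure $O(\rho_j)$, since $M$ is covered by $O(\rho_j^{-n})$ sets of diameter at most $\rho_j$. By Borel–Cantelli, almost every $x$ satisfies $\nu(\bar B(x,\rho_j))\ge\rho_j^{n+1}$ for all large $j$. Fix such an $x$ that also satisfies (7).

Let $k_j$ be the largest $k$ with $\bar B(x,\rho_j)\subset B_k(x,\varepsilon)$. It is finite by (7), and $k_{j+1}>k_j$ by (8). For large $j$ we have $\rho_j^{n+1}\le e^{-k_jh/2}$. So there is an integer $b$, independent of $x$, such that $k_j\le bj/2$ for all large $j$.

Call $j$ *good* if $k_{j+1}-k_j\le b$. For large $L$, at least half of the indices $j<L$ are good. Hence the set $\{k_j:j\text{ good}\}$ has lower density at least $1/b$.

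Let $j$ be good. By maximality of $k_{j+1}$, some $z\in\bar B(x,\lambda\rho_j)$ is separated from $x$ by more than $\varepsilon$ at time $k_{j+1}+1\le k_j+b+1$. By uniform continuity of $f,\dots,f^{b+1}$,
$$|f^{k_j}(z)-f^{k_j}(x)|\ge\gamma,$$
where $\gamma>0$ is independent of $x$ and $j$.

Read $f^{k_j}|_{B(x,\rho_j)}$ in normal coordinates and rescale its domain. It then belongs to the family $\mathcal G$ of $K'$-quasiregular maps
$$g\colon B(0,1)\to\bar B(0,\varepsilon),\qquad g(0)=0,\qquad\max_{|y|\le\lambda}|g(y)|\ge\gamma.$$
By (F4), $\mathcal G$ is compact, and it contains no constant map.

By discreteness, each $g\in\mathcal G$ has no zero on some sphere $\{|y|=t\}$ with $t<1$. All nearby maps have modulus bounded below on this sphere, and have the same number of zeros inside it, counted with multiplicity. By compactness there are $\delta\in(0,\varepsilon)$ and $m$ such that every $g\in\mathcal G$ has $|g|>\delta$ on some such sphere and at most $m$ zeros inside it.

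It follows that $U_{k_j}(x,\delta)\subset B(x,\rho_j)$, with degree at most $m$. So $x\in A_{k_j}(\varepsilon,\delta,m)$.

Thus almost every $x$ lies in $A_k$ for a set of $k$ of lower density at least $1/b$. Fatou's lemma and the monotonicity of $\nu(A_k)$ give $\nu(A_k)\ge1/b$ for all $k$. ∎

### 6.2 Inverse branches

Let $(\hat f,\hat\mu)$ be the natural extension of $(f,\mu)$, acting on backward orbits $\hat x=(x_0,x_{-1},\dots)$. It is mixing. Fix $\varepsilon$ as in Lemma 5 for $\nu=\mu$, and put
$$R_\delta=\{\hat x:x_{-k}\in A_k(\varepsilon,\delta,1)\text{ for all }k\}.$$
For $\hat x\in R_\delta$, every $f^k$ has an inverse branch $B(x_0,\delta)\to\bar B(x_{-k},\varepsilon)$ sending $x_0$ to $x_{-k}$. The sets $R_\delta$ increase as $\delta$ decreases.

**Lemma 6.** *We have $\hat\mu(R_\delta)\to1$ as $\delta\to0$.*

*Proof.* Take $\delta,m,c$ from Lemma 5. The events $\{x_{-k}\in A_k(\varepsilon,\delta,m)\}$ decrease in $k$, so their intersection has measure at least $c$. Since $\mu(B_f)=0$, almost every $\hat x$ in this intersection avoids $B_f$.

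For such an $\hat x$, the degrees of $f^k$ on $U_k=U_k(x_{-k},\delta)$ are non-decreasing and bounded. So there is $k_0$ such that $f\colon U_{k+1}\to U_k$ is a homeomorphism for all $k\ge k_0$. Also $f^{k_0}$ is a local homeomorphism at $x_{-k_0}$. Hence $\hat x\in R_{\delta'}$ for small $\delta'$.

Thus $R=\bigcup_{\delta>0}R_\delta$ has positive measure. If $\hat x\in R_\delta$ and $B(x_{-1},\delta')\subset U_1(x_{-1},\delta)$, then $\hat f^{-1}\hat x\in R_{\delta'}$. So $\hat f^{-1}(R)\subset R$, and ergodicity gives $\hat\mu(R)=1$. ∎

**Lemma 7.** *Let $0<\delta'<\delta\le\varepsilon$ and $\rho>0$. For all sufficiently large $k$, every continuous branch $g\colon B(a,\delta)\to\bar B(g(a),\varepsilon)$ of $f^{-k}$ with $a\in J$ satisfies $g(B(a,\delta'))\subset B(g(a),\rho)$.*

*Proof.* Otherwise there are counterexamples $g_j$ with $k_j\to\infty$, $a_j\to a$ and $g_j(a_j)\to a'\in J$. By (F4), a subsequence converges on $B(a,\delta)$ to a non-constant quasiregular map taking $a$ to $a'$. By stability of the degree, the images of these $g_j$ eventually contain a fixed neighbourhood of $a'$. This neighbourhood has positive $\mu$-measure. But $P\mu=\mu$ implies that the image of $g_j$ has measure at most $d^{-k_j}$, a contradiction. ∎

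### 6.3 Repelling periodic points

We can now use the counting argument of Briend and Duval [BD]. Let $W$ be open and $\tau>0$. Choose $\delta<\varepsilon$ with $\hat\mu(R_\delta)>1-\tau$.

Choose finitely many disjoint compact sets $C_j\subset W\cap J$, of positive measure and diameter less than $\delta/8$, with $\sum_j\mu(C_j)>\mu(W)-\tau$. Choose $\rho<\delta/8$ so that their $\rho$-neighbourhoods are disjoint and lie in $W$. Fix $c_j\in C_j$ and put $V_j=B(c_j,\delta/4)$.

Suppose $\hat x\in R_\delta$ and $x_0,x_{-k}\in C_j$. Let $g$ be the corresponding branch of $f^{-k}$. Since $\overline{V_j}\subset B(x_0,\delta/2)$, Lemma 7 gives
$$g(\overline{V_j})\subset B(x_{-k},\rho)\subset V_j$$
for all large $k$, uniformly in $\hat x$. By Brouwer's theorem, $g$ has a fixed point $z$, which lies within $\rho$ of $C_j$.

The iterates $g^l\colon V_j\to V_j$ are branches of $f^{-kl}$, and $g(\overline{V_j})$ is a compact subset of $V_j$. So Lemma 7 shows that $g^l\to z$ uniformly on $V_j$. Thus $z$ is a repelling fixed point of $f^k$, and $z=\lim_lg^l(c_j)\in J$.

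Let $n_{j,k}$ be the number of distinct branches $g|_{V_j}$ obtained in this way. Their images are distinct components of $f^{-k}(V_j)$, so their fixed points are distinct. Each branch satisfies $\mu(g(C_j))=d^{-k}\mu(C_j)$. Therefore
$$\hat\mu\big(R_\delta\cap\{x_0\in C_j\}\cap\{x_{-k}\in C_j\}\big)\le n_{j,k}\,d^{-k}\mu(C_j).$$
By mixing, the left side tends to $\hat\mu(R_\delta\cap\{x_0\in C_j\})\,\mu(C_j)$. Dividing by $\mu(C_j)$ and summing over $j$ gives
$$\liminf_{k\to\infty}d^{-k}\sum_jn_{j,k}\ge\mu(W)-2\tau.$$
Since $\tau$ is arbitrary and $\operatorname{supp}\mu=J$, this proves (a).

### 6.4 Uniqueness of the measure of maximal entropy

We follow Lyubich's strategy [L], using Lemma 5 to produce preimages. It suffices to prove uniqueness for an iterate, so assume $d>K_I(f)$. Let $Y$ be as in Step 1 of §5.

By the ergodic decomposition, it suffices to show that every ergodic $\nu\ne\mu$ with entropy $h>0$ has $h<\log d$. Such a measure is non-atomic. Orbits outside $Y$ converge to a finite set, so $\operatorname{supp}\nu\subset Y$ by Poincaré recurrence.

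Choose a continuous $\varphi$ with $\int\varphi\,d\mu=0$ and $\int\varphi\,d\nu=3$. Put $S_k=\sum_{j<k}\varphi\circ f^j$.

*Few preimages have large $S_k$.* By Theorem B, for some large $L$,
$$\Lambda^LS_L=\sum_{j=1}^L\Lambda^j\varphi\le L/4\quad\text{on }Y.$$
By Taylor expansion, there is $t>0$ with $\Lambda^L(e^{tS_L})\le e^{tL/2}$ on $Y$. We have
$$\Lambda^{k+L}(e^{tS_{k+L}})=\Lambda^k\big(e^{tS_k}\Lambda^L(e^{tS_L})\big).$$
Since $f^{-1}(Y)\subset Y$, it follows that $\Lambda^k(e^{tS_k})\le Ce^{tk/2}$ on $Y$. Hence
$$\#\{z\in f^{-k}(y):S_k(z)\ge k\}\le Cd^ke^{-tk/2}\qquad(y\in Y).\tag{9}$$

*The measure $\nu$ produces many such preimages.* Let $\eta>0$. Choose $\varepsilon$ so small that Lemma 5 applies, that (7) holds with $2\varepsilon$, and that $|\varphi(x)-\varphi(z)|\le1$ when $|x-z|\le\varepsilon$. Take $\delta,m,c$ from Lemma 5. Let $F\subset\operatorname{supp}\nu$ be a finite set whose open $\delta$-neighbourhood contains $\operatorname{supp}\nu$.

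Let $G_k$ be the set of $x\in A_k(\varepsilon,\delta,m)\cap\operatorname{supp}\nu$ such that
$$S_k(x)\ge2k\qquad\text{and}\qquad\nu(B_k(x,2\varepsilon))\le e^{-k(h-\eta)}.$$
By Birkhoff's theorem and (7), $\nu(G_k)\ge c/2$ for large $k$. Take a maximal subset of $G_k$ in which no point lies in the ball $B_k(\cdot,2\varepsilon)$ about another. These balls cover $G_k$, so the subset has at least $(c/2)e^{k(h-\eta)}$ points. The balls $B_k(x,\varepsilon)$ about its points are disjoint.

For each such $x$, we have $f^k(B_k(x,\varepsilon))\supset B(f^k(x),\delta)$, because $x\in A_k$. So $B_k(x,\varepsilon)$ contains a point $z\in f^{-k}(F)$, and $S_k(z)\ge k$. By (9),
$$\frac c2\,e^{k(h-\eta)}\le C\,(\#F)\,d^ke^{-tk/2}.$$
Let $k\to\infty$ and then $\eta\to0$. Since $t$ does not depend on $\eta$, we obtain $h\le\log d-t/2<\log d$. This completes the proof of Theorem C. ∎
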